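\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\osc}{\operatornamewithlimits{osc}}
\renewcommand{\div}{\operatorname{div}}

\title{On the optimal regularity of entropy solutions\\ in the case of a non-smooth flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the optimal Sobolev regularity of bounded periodic entropy solutions to a conservation law in $n\ge2$ space variables whose flux is of class $C^\beta$, $0\le\beta\le2$, and deviates from affine functions by at least $c\ell^\gamma$ on segments of length $\ell$. The critical exponent is $2/(\gamma+\sqrt{(\gamma+2)^2-8\beta})$. For $\beta<\gamma$ it is strictly less than the exponent suggested by plane waves. As a consequence, we improve the regularity theorem of Lions, Perthame and Tadmor under its original hypotheses. We also find the optimal exponent for degenerate parabolic equations whose flux and diffusion are only continuous.
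\end{abstract}

\section{Introduction}
We study the smoothness of bounded solutions, in $\Pi=(0,+\infty)\times\R^n$, of the equation
\begin{equation}\label{par}
u_t+\div_x\varphi(u)-\Delta_xg(u)=0
\end{equation}
with a continuous flux vector $\varphi$ and a continuous non-decreasing function $g$. Most of the paper concerns the case of constant $g$, that is, the conservation law
\begin{equation}\label{con}
u_t+\div_x\varphi(u)=0.
\end{equation}
The initial condition is
\begin{equation}\label{ini}
u(0,x)=u_0(x),\qquad 0\le u_0\le1.
\end{equation}
Unless stated otherwise, $u_0$ is periodic, so that it is a function on $\T^n=\R^n/\Z^n$. We write $u\vee v=\max(u,v)$ and $u\wedge v=\min(u,v)$, and use the following notions, which go back to Kruzhkov \cite{Kr} and Carrillo \cite{Car}.

\begin{definition}
Let $u\in L^\infty(\Pi)$ and $\nabla_xg(u)\in L^2_{loc}$. Then $u$ is an entropy sub-solution (e.sub-s.) if for all $k\in\R$
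\begin{equation}\label{mk}
m_k:=-(u\vee k)_t-\div_x\varphi(u\vee k)+\Delta_xg(u\vee k)\ge0\quad\mbox{in }\mathcal D'(\Pi)
\end{equation}
and $(u(t,\cdot)-u_0)^+\to0$ in $L^1_{loc}$ as $t\to0$ outside a null set. It is an entropy super-solution (e.super-s.) if the opposite inequality holds with $u\wedge k$ in place of $u\vee k$, and $(u_0-u(t,\cdot))^+\to0$. A function with both properties is an entropy solution (e.s.).
\end{definition}

Panov proved that the maximum of two e.sub-s. is an e.sub-s. \cite[Theorem~3.1]{Pa}, and that an e.sub-s. lies below an e.super-s. with the same periodic initial function \cite[Theorem~1.2]{Pa}. So our problem has exactly one e.s., this e.s. is periodic, and the $L^1(\T^n)$-distance between two e.s. does not increase. In particular,
$$
\omega_t(r)=\sup_{|h|\le r}\int_{\T^n}|u(t,x+h)-u(t,x)|dx
$$
does not increase in $t$. Together with the equation this gives $u\in C([0,+\infty),L^1(\T^n))$.

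For $t>0$ the nonlinearity makes $\omega_t(r)$ small uniformly in $u_0$. For a continuous flux this is known in a qualitative form, as strong precompactness \cite{Pa94}. Lions, Perthame and Tadmor \cite{LPT} considered $\varphi\in C^2$ such that, for some $\alpha\in(0,1]$,
\begin{equation}\label{lpt}
\operatorname{meas}\{k\in[0,1]:\ |\tau+\xi\cdot\varphi'(k)|\le\varepsilon\}\le C\varepsilon^\alpha\qquad(\tau^2+|\xi|^2=1,\ \varepsilon>0).
\end{equation}
They proved that e.s. of (\ref{con}) belong to $W^{s,1}_{loc}$ for $s<\alpha/(2+\alpha)$, and conjectured that the optimal exponent is $\alpha$. The larger exponents obtained in \cite{TT,GL} require further hypotheses on the flux. Methods that use only the finiteness of the entropy production cannot reach $\alpha$, see \cite{DW,GP}. For a smooth flux, $\alpha$ is the exponent of oscillating plane waves \cite{Ju,CHJ}. A proof of the conjecture was announced in arXiv:1810.05861, but the later paper \cite{GGJJ} lists it as open.

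Here we determine the optimal exponent for fluxes of limited smoothness. Condition (\ref{lpt}) has no meaning for a continuous flux. As in the one-dimensional theory of Marconi \cite{Ma}, we measure nonlinearity by the distance from affine functions:
\begin{equation}\label{nd}
\osc_{k\in J}\,(\tau k+\xi\cdot\varphi(k))\ge c_0|\xi|\,|J|^\gamma\quad\mbox{for all }\tau\in\R,\ \xi\in\R^n\mbox{ and all segments }J\subset[0,1].
\end{equation}
For a smooth flux satisfying (\ref{lpt}) one can take $\gamma=1+1/\alpha$. Plane waves, and the conjecture, therefore suggest the exponent $\min(1,1/(\gamma-1))$. The true exponent turns out to be
$$
s_*(\beta,\gamma)=\frac{2}{\gamma+\sqrt{(\gamma+2)^2-8\beta}},
$$
where $\varphi\in C^\beta$. For $\beta>0$ this means that the derivative of order $\lceil\beta\rceil-1$ is H\"older continuous with exponent $\beta+1-\lceil\beta\rceil$; its H\"older constant is denoted by $[\varphi]_\beta$. The class $C^0$ consists of all continuous functions.

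Our main results are the next two theorems.

\begin{theorem}\label{th1}
Let $0\le\beta\le2$, $\gamma\ge\max(1,\beta)$, and let $\varphi\in C^\beta$ satisfy (\ref{nd}). Then for $0<s<s_*(\beta,\gamma)$ and $t>0$ the e.s. of (\ref{con}), (\ref{ini}) satisfies $\omega_t(r)\le Cr^s$, with $C$ independent of $u_0$ and $r$. In particular, $u(t,\cdot)\in W^{s,1}(\T^n)$ for all such $s$.
\end{theorem}

\begin{theorem}\label{th2}
Let $n\ge2$, $\gamma\ge1$, $0\le\beta<\gamma$ and $s>s_*(\beta,\gamma)$. There are a flux $\varphi\in C^\beta$ satisfying (\ref{nd}) and a periodic function $u_0$ such that the e.s. of (\ref{con}), (\ref{ini}) has $\sup_{r>0}r^{-s}\omega_t(r)=+\infty$ for all $t\in[0,1]$.
\end{theorem}

If $\beta<\gamma$ then $s_*<\min(1,1/(\gamma-1))$. So in several dimensions the plane wave exponent is wrong in every class $C^\beta$ with $\beta<\gamma$. On the positive side we obtain the following.

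\begin{corollary}\label{cor}
Let $\varphi\in C^2$ satisfy (\ref{lpt}). Then every e.s. of (\ref{con}), (\ref{ini}), periodic or not, has $u(t,\cdot)\in W^{s,1}_{loc}(\R^n)$ for all $t>0$ and
$$
s<\frac{\alpha}{1+\sqrt{(1-\alpha)(1+3\alpha)}}.
$$
\end{corollary}

This exceeds $\alpha/(2+\alpha)$ for every $\alpha$. To our knowledge it is the first improvement of the exponent of \cite{LPT} that holds in all dimensions without additional hypotheses. Finally, for the general equation (\ref{par}) considered in \cite{Pa} we prove

\begin{theorem}\label{th3}
Let $\varphi,g$ be continuous, $\gamma\ge1$, and let
$\osc_J(\tau k+\xi\cdot\varphi(k))+\osc_Jg\ge c_0|J|^\gamma$
for all $\tau\in\R$, $|\xi|=1$ and all segments $J\subset[0,1]$. Then the e.s. of (\ref{par}), (\ref{ini}) satisfies $\omega_t(r)\le C(r|\ln r|)^{1/(\gamma+1)}$ for $t>0$, $r\le1/2$, with $C$ independent of $u_0$ and $r$.
\end{theorem}

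Since $s_*(0,\gamma)=1/(\gamma+1)$, this exponent is also optimal for $n\ge2$.

The proof of Theorem~\ref{th1} rests on the monotonicity of the $L^1$-distance between $u$ and its translates. It implies that little entropy is produced at levels close to the values which $u$ takes nearby, and only these levels are needed to estimate $\omega_t$. We use the kinetic function of \cite{LPT}. Pairing its mollification with the entropy production is an idea from Perthame's uniqueness proof \cite{Pe}, see also Brenier \cite{Br}. Theorem~\ref{th2} is proved with sub- and super-solutions made of zigzag shocks, whose facets split into many weaker zigzag shocks, and so on.

\section{Preliminaries}
Let $z=(t,x)$ and $A(k)=(k,\varphi(k))$. We denote by $\pi_J(v)$ the point of a segment $J$ nearest to $v$, and put $\chi_k=\one_{\{u>k\}}$. In the first two subsections $u$ is the e.s. of (\ref{con}), (\ref{ini}), and (\ref{nd}) holds. The measures $m_k$ in (\ref{mk}) have mass at most $1$ on $(0,+\infty)\times\T^n$ and vanish for $k\notin(0,1)$. Moreover,
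\begin{equation}\label{trunc}
\div_zA(\pi_{[a,k]}(u))=m_k-m_a,\qquad a\le k.
\end{equation}

\subsection{An estimate for level sets}
Let $K_J$ be the convex hull of the vectors $A(k)-A(k')$, $k,k'\in J$.

\begin{lemma}\label{lem1}
For each segment $J\subset[0,1]$ of length $\ell$ there are levels $k_0,\dots,k_{n+1}\in J$, independent of $u$, with the following property. Let $k$ be an interior point of $J$, $|h|\le r$, and let $E$ be a Borel set such that $E'=E+Cr\ell^{-\gamma}K_J\subset(0,+\infty)\times\T^n$. Then
$$
\int_E|\chi_k(t,x+h)-\chi_k(t,x)|dz\le C|E'\cap\{u\in J\}|+Cr\ell^{-\gamma}\sum_im_{k_i}(E').
$$
Here $C$ depends only on $n$ and $c_0$.
\end{lemma}

\begin{proof}
Let $k_0=\min J$. Choose $k_1,\dots,k_{n+1}\in J$ to maximize $|\det V|$, where $V$ has the columns $A(k_i)-A(k_0)$. By (\ref{nd}) the matrix $V$ is invertible. By Cramer's rule, the coordinates of $V^{-1}(A(v)-A(k_0))$, $v\in J$, lie in $[-1,1]$. Hence (\ref{nd}) gives $|\xi|\le C\ell^{-\gamma}|V^T(\tau,\xi)|$, and by duality $|V^{-1}(0,h)|\le\lambda:=Cr\ell^{-\gamma}$.

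Write $\chi=\chi_k$ and $V^{-1}(A(\pi_{[k_0,k_i]}(u))-A(k_0))=\chi e_i+F_i$. The fields $F_i$ are bounded and vanish where $u\notin J$. In the variables $y$ given by $z=\lambda Vy$, identity (\ref{trunc}) becomes
\begin{equation}\label{grad}
\partial_i\chi=\mu_i-\div F_i,\qquad\mu_i=\lambda(m_{k_i}-m_{k_0}).
\end{equation}
Take concentric balls $B_1,B_2,B_3$ of radii $1,2,3$ and put $X=\sum_i|\mu_i|(B_3)+|B_3\cap\{u\in J\}|$. We claim that $\chi$ is constant on $B_2$ outside a set of measure at most $CX$. We may suppose that $X$ is small. With the fundamental solution $\mathcal N$ of the Laplacian, set
$$
f_1=\sum_i\partial_i\mathcal N*(\one_{B_3}\mu_i),\qquad f_2=-\sum_i\partial_i\div\,\mathcal N*(\one_{B_3}F_i).
$$
Then $\|f_1\|_{L^1(B_3)}+\|f_2\|_{L^2}^2\le CX$, and $f_0=\chi-f_1-f_2$ is harmonic in $B_3$. Test the identity $\partial_if_0=\mu_i-\div F_i-\partial_i(f_1+f_2)$ with smooth radial functions. By the mean value property, $|\nabla f_0|\le C\sqrt X$ in $B_2$, so that $\osc_{B_2}f_0<1/3$. As $\chi$ takes only the values $0$ and $1$, it is constant on $B_2\cap\{|f_1|<1/6,\ |f_2|<1/6\}$. Chebyshev's inequality proves the claim.

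Thus the integral of $|\chi(t,x+h)-\chi(t,x)|$ over $B_1$ is at most $CX$. It remains to integrate this bound over all centers in the unit neighborhood of $E$ and return to the variables $z$.
\end{proof}

\subsection{Entropy production near the values of the solution}\label{sub2}
Here $0<\beta\le2$, $\gamma\ge\max(1,\beta)$, and $\varphi$ is extended to $\R$ in the class $C^\beta$. Fix $t_0>0$ and numbers
$$
R>0,\qquad\delta\in\{1/2,1/4,\dots\},\qquad D\ge\max(\delta,\omega_{t_0}(R)),\qquad\eta=\delta/D\le1.
$$
Constants $C,c$ may depend on $\varphi,n,\beta,\gamma,t_0$, but not on these numbers or on $u_0$. Let $S=(2t_0,5t_0)\times\T^n$.

Consider the probability density $\rho(t,x)=cR^{-n}\rho_0(t)\exp(-\sqrt{1+|x|^2/R^2})$, where $\rho_0$ is a mollifier supported in $(0,\epsilon)$, $\epsilon<t_0$. It satisfies
\begin{equation}\label{rho}
|\nabla_x\rho|\le\rho/R,\qquad\rho(t,x+y)\le e^{|y|/R}\rho(t,x).
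\end{equation}
For $z\in\bar S$ define probability measures $\nu_z$ by $\int f\,d\nu_z=(f(u)*\rho)(z)$, and put
$$
Y(z,k)=\nu_z((k,+\infty)),\qquad\bar m(z,k)=(m_k*\rho)(z)=-\div_z\int A(v\vee k)d\nu_z(v)\ge0.
$$
Both functions are smooth in $z$. With respect to $k$, the function $Y$ is non-increasing and $\bar m$ is continuous. We often omit $z$. Since $\omega_{t_0}$ is subadditive and $u$ is continuous in time, we can take $\epsilon$ so small that for $2t_0\le t\le5t_0$
\begin{equation}\label{D}
\int_{\T^n}\!\int\min(Y,1-Y)\,dk\,dx\le\int_{\T^n}\iint|v-v'|\,d\nu_z(v)d\nu_z(v')\,dx\le CD.
\end{equation}
Let $H(y)=-(y+\delta)\ln(y+\delta)-(1-y+\delta)\ln(1-y+\delta)$. This function is concave, so the Stieltjes measure $\kappa_z(dk)=\bar m\,d_kH'(Y)$ is nonnegative.

\begin{lemma}\label{lem2}
We have $\int_S\kappa_z(\R)dz\le CD|\ln\delta|$.
\end{lemma}

\begin{proof}
Let smooth $\varphi^j$ tend to $\varphi$ uniformly. Define $\bar m^j$ by the last expression for $\bar m$, with $\varphi^j$ in place of $\varphi$ and with the same $\nu_z$. Then $\partial_k\bar m^j=Y_t+(\varphi^j)'(k)\cdot\nabla_xY$, and $\bar m^j\to\bar m$ uniformly. Multiply by $H'(Y)$, integrate over $\T^n\times(0,1)$, integrate by parts in $k$, and let $j\to\infty$. Since $\bar m(0)=\bar m(1)=0$, we get
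$$
\frac{d}{dt}\int_{\T^n}\int_0^1(H(Y)-H(0))\,dk\,dx=-\int_{\T^n}\kappa_z(\R)dx.
$$
Now use (\ref{D}) and the bounds $0\le H(y)-H(0)\le C|\ln\delta|\min(y,1-y)$.
\end{proof}

From now on $J\subset[0,1]$ is a dyadic segment of length $\ell\in[\delta,1]$, and $3J$, $5J$ are its concentric dilates. Let $a_J$ be the value of $\varphi'$ at the center of $J$ if $\beta>1$, and $a_J=0$ otherwise. Put $L_J=\partial_t+a_J\cdot\nabla_x$, $\beta_0=\min(\beta,1)$ and
$$
\E_J(z)=\frac{\ell^{\beta-\beta_0}}{R}\iint|\pi_{5J}(v)-\pi_{5J}(v')|^{\beta_0}d\nu_z(v)d\nu_z(v').
$$
Convolving (\ref{trunc}) with $\rho$, we find for $[a,k]\subset5J$ that
\begin{equation}\label{lin}
L_J\int_a^kY(k')dk'=\bar m(k)-\bar m(a)-e(k),\qquad|e(k)|\le C\E_J.
\end{equation}
Indeed, $e(k)=\div_x\int\tilde\varphi(\pi_{[a,k]}(v))d\nu_z(v)$, where $\tilde\varphi(v)=\varphi(v)-a_Jv$. The bound follows from (\ref{rho}), from $\int\nabla_x\rho=0$, and from $|\tilde\varphi(v)-\tilde\varphi(v')|\le C\ell^{\beta-\beta_0}|v-v'|^{\beta_0}$ on $5J$. Further,
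\begin{equation}\label{sumE}
\ell^{1-\gamma}\sum_{|J|=\ell}\int_S\E_J\,dz\le C\delta^{\beta-\gamma}D/R.
\end{equation}
For $\beta\ge1$ this follows from (\ref{D}), because the segments $5J$ have bounded overlap and $\gamma\ge\beta$. For $\beta<1$ we use $\gamma\ge1$, $\delta\le D$ and
$\sum_J|\pi_{5J}(v)-\pi_{5J}(v')|^\beta\le C(\delta^\beta+\delta^{\beta-1}|v-v'|)$.

Let $y_J^-\ge y_J^+$ be the mean values of $Y$ over the left and the right thirds of $3J$. Set
$$
q_J=y_J^--y_J^+,\qquad o_J=\min(y_J^+,1-y_J^-),\qquad G_J=\{z\in S:\ q_J\ge\eta(o_J+\delta)\}.
$$
Thus $G_J$ consists of the points near which $u$ takes values in $3J$ sufficiently often. By monotonicity of $Y$,
\begin{equation}\label{qo}
\nu_z(J)\le q_J,\qquad\ell\,o_J\le\int_J\min(Y,1-Y)dk.
\end{equation}

\begin{lemma}\label{lem3}
Let $M_J=\sup_{k\in3J}\int_{G_J}\bar m(z,k)dz$. Then
$$
\sum_{|J|=\ell}M_J\le C\Bigl(\ell+\frac{D^2|\ln\delta|}{\delta}+\sum_{|J|=\ell}\int_S\E_J\,dz\Bigr).
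$$
\end{lemma}

\begin{proof}
For $y,y'\in[0,1]$ let
$$
F(y,y')=F_0(y,y')+F_0(1-y,1-y'),\qquad F_0(y,y')=\frac{(y-y')^2}{|y-y'|+\eta(y+y'+\delta)}.
$$
We can write $F_0=\Sigma f((y-y')/\Sigma)$, where $\Sigma=y+y'+\delta$, $f(s)=s^2/(|s|+\eta)$ and $0\le f''\le2/\eta$. Therefore
\begin{equation}\label{F1}
|\partial_1F|\le6,\qquad0\le\partial_1^2F\le-8\eta^{-1}H''(y).
\end{equation}
The function $F$ is symmetric, nonnegative and vanishes for $y=y'$. By convexity, $\partial_1F$ has the sign of $y-y'$ and $|\partial_1F|\ge F/|y-y'|$. This implies that
\begin{equation}\label{F2}
|\partial_1F|\ge1/8\quad\mbox{if}\quad\eta\,(\min(y,y',1-y,1-y')+\delta)\le3|y-y'|.
\end{equation}
For a segment $[a,b]\subset5J$ introduce
$$
\Phi(z)=\frac12\int_a^b\!\!\int_a^bF(Y(k),Y(k'))dk\,dk',\qquad p(k)=\int_a^b\partial_1F(Y(k),Y(k'))dk'.
$$
Then $0\le\Phi\le C\ell^2\nu_z(5J)$ and $p(a)\ge0\ge p(b)$. By (\ref{F1}), $|p|\le C\ell$ and $0\le-dp\le C\ell\eta^{-1}d_kH'(Y)$. We have $L_J\Phi=\int_a^bp\,L_JY\,dk$, and $L_JY=\partial_k(\bar m-e)$ by (\ref{lin}). Integration by parts gives
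$$
p(a)\bar m(a)+|p(b)|\bar m(b)\le-L_J\Phi+C\ell\,(\eta^{-1}\kappa_z(5J)+\E_J).
$$
Consequently,
\begin{equation}\label{ends}
\int_S\bigl(p(a)\bar m(a)+|p(b)|\bar m(b)\bigr)dz\le C\ell\Bigl(\ell\int_{\T^n}\nu_{(2t_0,x)}(5J)dx+\int_S\bigl(\eta^{-1}\kappa_z(5J)+\E_J\bigr)dz\Bigr).
\end{equation}

Fix $k\in3J$ and let $z\in G_J$. Suppose that $Y(k)\ge(y_J^-+y_J^+)/2$. For $k'>\max3J$ we have $Y(k)-Y(k')\ge q_J/2$ and $\min(Y(k'),1-Y(k))\le o_J+q_J/2$. So (\ref{F2}) applies, and $p(a)\ge\ell/8$ for the segment $[a,b]=[k,\max5J]$. In the opposite case we find in the same way that $|p(b)|\ge\ell/8$ for $[a,b]=[\min5J,k]$. Add the inequalities (\ref{ends}) for these two segments. We see that $M_J$ is at most a constant multiple of the bracket on the right of (\ref{ends}). Summation over $J$ and Lemma~\ref{lem2} finish the proof.
\end{proof}

\subsection{Nested shocks}
In this subsection $n\ge2$, $\gamma\ge1$, and $\beta\in(0,\gamma)$ is not an integer. All functions of $x$ depend only on $(x_1,x_2)$.

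For a piecewise constant function the entropy inequalities reduce to conditions on the jumps. Let a straight jump separate states $a<b$. Let its unit normal $\nn$ point towards $b$, and let $v$ be its normal speed. The conditions for an e.sub-s. and for an e.super-s. are, respectively,
\begin{equation}\label{jump}
\nn\cdot(\varphi(b)-\varphi(k))\le v(b-k),\qquad\nn\cdot(\varphi(k)-\varphi(a))\ge v(k-a)\qquad(a\le k\le b).
\end{equation}

\begin{lemma}\label{lem4}
For each $\vartheta\in C([0,1])$ there is $\Psi\in C^\beta(\R,\R^n)$, vanishing outside $(0,1)$, such that $[\Psi]_\beta\le C$, $|\Psi_1|\le\Psi_2\le2k(1-k)$ on $[0,1]$, and $\Psi+\vartheta e_2$ satisfies (\ref{nd}). The constants $C,c_0$ do not depend on $\vartheta$.
\end{lemma}

\begin{proof}
Take a compactly supported orthogonal wavelet of class $C^{\lceil\beta\rceil}$ which is orthogonal to affine functions \cite{Da}. For a fixed large $N$ and each dyadic $J\subset[0,1]$, choose $n$ distinct wavelets of scale $2^{-N}|J|$ supported in the middle third of $J$. Normalize them in $L^\infty$ and form from them a vector $\psi_J$. All the chosen wavelets are mutually orthogonal.

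Let $f=(k(1-k))^\gamma$ on $[0,1]$ and $f=0$ elsewhere. Let $C_J\psi_J$, with an $n\times n$ matrix $C_J$, be the orthogonal projection of $(f+\vartheta)e_2$ on the span of the components of $\psi_J$. Let $O_J$ be the orthogonal factor in a polar decomposition of $C_J$. Put
$$
\Psi=fe_2+P,\qquad P=\varepsilon\sum_J|J|^\gamma O_J\psi_J.
$$
As $\gamma>\beta$, the series converges in $C^\beta$. Its terms with $|J|>3\min(k,1-k)$ vanish at $k$, so $|P|\le f/2$ for a fixed small $\varepsilon$. The singular values of $C_J+\varepsilon|J|^\gamma O_J$ are at least $\varepsilon|J|^\gamma$. Hence one of the coefficients of $\tau k+\xi\cdot(\Psi+\vartheta e_2)$ with respect to $\psi_J$ is at least $c|\xi||J|^\gamma$ in modulus. This gives (\ref{nd}) for dyadic segments, and then for all segments.
\end{proof}

A \emph{bump} of width $a$ and aperture $M\ge1$ is a translate of $a^\beta(\Psi_1/M,\Psi_2,\dots,\Psi_n)(k/a)$; here $\vartheta=0$ unless stated otherwise. Bumps have uniformly bounded $[\,\cdot\,]_\beta$ and satisfy $M|\varphi_1|\le\varphi_2$. If $M\le a^{\beta-\gamma}$, they satisfy (\ref{nd}) on their supports with a uniform constant.

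\begin{definition}
Let $w,d\in(0,1]$ and $Q=[-d,d]^2$. A $(w,d,\Lambda)$-\emph{block} consists of:

(i) a flux $\varphi\in C^\beta(\R,\R^n)$ which vanishes outside $(0,w)$, has $[\varphi]_\beta\le\Lambda$ and $|\varphi_1|\le\varphi_2$, and satisfies (\ref{nd}) for $J\subset[0,w]$ with $c_0=1/\Lambda$;

(ii) a piecewise constant e.sub-s. $\underline u$ and e.super-s. $\bar u$ of (\ref{con}) in $(0,1)\times\R^2$, with values in $[0,w]$ and a common initial function, both equal to $w\one_{\{x_2>0\}}$ outside $Q$.

The block has \emph{oscillation} $(\delta,r)$ if there are a vector $h$, $|h|\le r$, and a set $E\subset Q\cap(Q-h)$ of area at least $d^2/\Lambda$ with the following property. For $x\in E$ and all $t$, we have $\underline u=\bar u$ at $x$ and at $x+h$, and the values at these two points differ by $\delta$.
\end{definition}

Given $w$ and $d$, put $M=w^{\beta-\gamma}$ and $\varrho=d/\lceil M\rceil$. Let $\Gamma(x_1)$ be the continuous function that vanishes for $|x_1|\ge d$ and has the slopes $M/2,-M/2,M/2,\dots$ on consecutive segments of length $\varrho$ in $[-d,d]$. Its height $M\varrho/2$ lies in $[d/4,d/2]$. By (\ref{jump}), the bump of width $w$ and aperture $M$, together with $\underline u=\bar u=w\one_{\{x_2>\Gamma(x_1)\}}$, is a block. Its constant $\Lambda$ does not depend on $w,d$. Taking $h=(\varrho,0)$, we see that it has oscillation $(w,dw^{\gamma-\beta})$. We call it the \emph{basic block}.

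\begin{lemma}\label{lem5}
There is $c_1\in(0,1)$, and for each $\hat\Lambda$ there are $c_2,\Lambda>0$, such that the following holds. Let
\begin{equation}\label{scales}
\hat w^\beta\le c_2\min(w^\gamma,dw^{1+\gamma-\beta}),\qquad\hat d=c_1dw^{\gamma-\beta-1}\hat w.
\end{equation}
If there is a $(\hat w,\hat d,\hat\Lambda)$-block with oscillation $(\delta,r)$, then there is a $(w,d,\Lambda)$-block with the same oscillation.
\end{lemma}

\begin{proof}
Let $M,\varrho,\Gamma$ be as above and let $\hat\varphi$ be the flux of the given block. Let $O$ be the rotation of the $(x_1,x_2)$-plane that maps $e_2$ to the upper normal of the rising segments of $\Gamma$.

\emph{The flux.} Choose a power of two $L$ with $w/8<L\hat w\le w/4$. We cut $[0,w]$ into tiles. There are $L$ \emph{copy tiles} of length $\hat w$. The $i$-th and the $(i+1)$-st of them are separated by a \emph{spike tile} of length $c_3w(2^{j(i)}/L)^{\gamma/\beta}$, where $2^{j(i)}$ is the largest power of two dividing $i$. As $\gamma>\beta$, the spike tiles have total length at most $w/4$ for a fixed small $c_3$. What is left forms two \emph{end tiles} $[0,a]$ and $[w-a,w]$, with $w/4\le a<7w/16$.

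Let $\theta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[a,w-a]$ and to $0$ outside $(0,w)$, with $|\theta'|\le C/w$ and $[\theta]_\beta\le Cw^{-\beta}$. Put $p=2M\max|\hat\varphi|\le C\hat\Lambda M\hat w^\beta$. For small $c_2$, condition (\ref{scales}) gives
\begin{equation}\label{pV}
p\le w^\beta,\qquad V:=p\max|\theta'|\le d/100.
\end{equation}
Define $\varphi=p\theta e_2+\psi$ as follows. On each copy tile $\psi$ is a translate of $O\hat\varphi$. On every other tile it is a bump of aperture $M$. For the end tiles we take $\vartheta$ in Lemma~\ref{lem4} to be the rescaled function $a^{-\beta}p\theta$. Then $[\varphi]_\beta\le\Lambda$, and (\ref{nd}) holds within each tile. By the choice of $p$,
\begin{equation}\label{cone}
M|\varphi_1|\le\varphi_2\quad\mbox{on }[0,w].
\end{equation}

Let us verify (\ref{nd}) for any $J\subset[0,w]$. This is clear if one tile covers a quarter of $J$. Otherwise the copy and spike tiles contained in $J$ cover at least half of $J$, and there is a spike tile among them. Let $j$ be the largest $j(i)$ for these spike tiles. Summing the lengths, we get $|J|\le C2^j\hat w\le Cw2^j/L$. On the longest of these spike tiles, the oscillation in (\ref{nd}) is at least
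$c|\xi|M^{-1}w^\beta(2^j/L)^\gamma\ge c|\xi||J|^\gamma$.

\emph{The barriers.} Let $B(x_1)$ be the continuous function that has the slopes $M/4,0,-M/4$ on the three thirds of each segment where $\Gamma$ rises, and vanishes elsewhere. Then $\max B=M\varrho/12\ge d/24$. To the $2L+1$ tiles, in increasing order, we assign the graphs of
$$
\Gamma_-=\Gamma-B,\qquad\Gamma+\frac{i-L}{2L}B\quad(i=1,\dots,2L-1),\qquad\Gamma_+=\Gamma+B.
$$
Let $U(x)$ be the total length of the tiles whose graphs lie below $x$. All slopes are less than $M$ in modulus, so by (\ref{cone}) every upper normal $\nn$ satisfies $\nn\cdot\varphi\ge0$. Where $B>0$ the slopes lie in $[M/4,3M/4]$, and the angle between $\nn$ and $Oe_2$ is less than $\pi/4$. Since $|\hat\varphi_1|\le\hat\varphi_2$, we obtain
\begin{equation}\label{pos}
\nn\cdot\psi\ge0\ \mbox{ on }[0,w]\quad\mbox{wherever }B>0.
\end{equation}

Over the middle third of a rising segment, the graphs are parallel segments of length at least $cd$, at mutual distances at least $c\varrho/L$. Note that $\varrho/L$ is comparable to $dw^{\gamma-\beta-1}\hat w$. So for small $c_1$ we can place disjoint translates of the square $O[-\hat d,\hat d]^2$ with centers on the graphs of the copy tiles, in such a way that they lie over the middle thirds, stay between $\Gamma\pm\frac34B$, and meet no other graph. Their total area can be made at least $cMLd\hat d\ge cd^2$.

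In each square replace $U$ by the rotated and translated e.sub-s. of the given block, plus the left end point of the corresponding tile. This creates no jump on the boundary of the square. Call the result $\underline U$, and define $\bar U$ in the same way with the e.super-s. Finally, put
$$
\underline u=\begin{cases}0,&x_2<\Gamma_+\wedge(\Gamma_-+Vt),\\ \underline U&\mbox{otherwise},\end{cases}
\qquad
\bar u=\begin{cases}w,&x_2>\Gamma_-\vee(\Gamma_+-Vt),\\ \bar U&\mbox{otherwise}.\end{cases}
$$
By (\ref{pV}) the moving lines do not reach the small squares for $t\le1$. Outside these squares $\underline u$ has jumps of three kinds, and each satisfies the first inequality in (\ref{jump}):

(a) Stationary jumps across one copy or spike tile, located where $B>0$. Here $\varphi=pe_2$ at both states, and we use (\ref{pos}).

(b) Stationary jumps with upper state $w$. Here $\varphi(w)=0$ and $\nn\cdot\varphi\ge0$.

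(c) Jumps from $0$ to an end point $b\in[a,w-a]$ of a tile, located where $B>0$, with normal speed $V\nn_2$. By (\ref{pos}),
$\nn\cdot(\varphi(b)-\varphi(k))\le\nn_2\,p\,(\theta(b)-\theta(k))\le V\nn_2(b-k)$.

Hence $\underline u$ is an e.sub-s. Symmetrically, $\bar u$ has jumps of kind (a), stationary jumps with lower state $0$, and jumps from $b$ to $w$ with normal speed $-V\nn_2$. For the latter, $\nn\cdot(\varphi(k)-\varphi(b))\ge-V\nn_2(k-b)$. Hence $\bar u$ is an e.super-s. The oscillation is inherited from the small squares, with the vector $Oh$.
\end{proof}

\section{Main results}
We begin with an inequality that links two spatial scales.

\begin{proposition}\label{pro}
Under the assumptions of Subsection~\ref{sub2}, let $r\delta^{\beta-\gamma}\le cR$ and $r\delta^{1-\gamma}\le c$ with a sufficiently small $c$. Then
$$
\omega_{4t_0}(r)\le C\ln^2\delta\,\Bigl[\delta+r+\frac{rD}{\delta^\gamma}\Bigl(D+\frac{\delta^\beta}{R}\Bigr)\Bigr].
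$$
\end{proposition}

\begin{proof}
For a dyadic segment $J$ of length $\ell\in[\delta,1]$ put
$$
T_\ell=C_1r\ell^{1-\gamma},\qquad P_J=\{(s,sa_J+y):\ |s|\le T_\ell,\ |y|\le R\}.
$$
We take $C_1$ large and then $c$ small. Then $P_J$ contains the set $Cr\ell^{-\gamma}K_J$ of Lemma~\ref{lem1}. If $\hat J$ is the dyadic parent of $J$, then $T_\ell|a_J-a_{\hat J}|\le R$, and so $P_J\subset2^\gamma P_{\hat J}$. Also $S_0+2^{\gamma+2}P_J\subset S$, where $S_0=(3t_0,4t_0)\times\T^n$.

Call $J$ \emph{occupied} at $z\in S_0$ if $z+2^\gamma P_J\subset G_J$. For a given $z$, start from $[0,1]$ and keep bisecting every occupied segment of length greater than $\delta$. This produces a partition of $[0,1]$. Let $E_J$ be the set of $z\in S_0$ for which $J$ belongs to the partition, and let $E_J'=E_J+P_J$.

Fix $|h|\le r$ and let $W(\cdot,k)=|\chi_k(t,x+h)-\chi_k(t,x)|*\rho$. Apply Lemma~\ref{lem1} to the translates of $u$ and average with the weight $\rho$. Since the $L^1$-distance between e.s. does not increase,
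\begin{align}
t_0\|u(4t_0,\cdot+h)-u(4t_0,\cdot)\|_1&\le\int_{S_0}\int_0^1W\,dk\,dz=\sum_J\int_J\int_{E_J}W\,dz\,dk\nonumber\\
&\le C\sum_J\Bigl(\ell\int_{E'_J}\nu_z(J)dz+T_\ell\sum_i\int_{E'_J}\bar m(z,k_i)dz\Bigr).\label{sum}
\end{align}
If $\ell<1$, the parent $\hat J$ is occupied at each point of $E_J$. Hence $E_J'\subset G_{\hat J}$, and the second term in (\ref{sum}) is at most $CT_\ell M_{\hat J}$. For $\ell=1$ this term is at most $Cr$.

The first terms with $\ell=\delta$ add up to at most $C\delta$. Now let $\ell>\delta$, so that $J$ is not occupied at the points of $E_J$. For each $z\in E'_J$ there is then $s$ with $|s|\le(2^\gamma+1)T_\ell$ such that $z+s(1,a_J)$ differs from a point of $S\setminus G_J$ by a spatial vector of length at most $(2^\gamma+1)R$. By (\ref{rho}), a shift by such a vector changes $q_J$ and $o_J$ by bounded factors. So, for a suitable constant $C_2\ge1$, the Lipschitz function
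$$
\Theta=\bigl(q_J-C_2\eta(o_J+\delta)\bigr)^+
$$
vanishes at $z+s(1,a_J)$. It also vanishes outside $G_J$. By (\ref{lin}), $\ell|L_Jy_J^\pm|$ is bounded by $C\E_J$ plus the values of $\bar m$ at two fixed points of $3J$. Integrating along lines parallel to $(1,a_J)$, we obtain
$$
\ell\int_{E'_J}\Theta\,dz\le C\ell\,T_\ell\int_{G_J}|L_J\Theta|dz\le CT_\ell\Bigl(M_J+\int_S\E_J\,dz\Bigr).
$$
By (\ref{qo}) and (\ref{D}),
$$
\nu_z(J)\le\Theta+C_2\eta(o_J+\delta),\qquad\sum_{|J|=\ell}\ell\int_S\eta(o_J+\delta)dz\le C\eta D=C\delta.
$$

Combine these bounds with Lemma~\ref{lem3} and (\ref{sumE}). The segments of a given length $\ell$ contribute to (\ref{sum}) at most
$$
C\bigl(\delta+r+r\ell^{2-\gamma}+r\delta^{-\gamma}D^2|\ln\delta|+r\delta^{\beta-\gamma}D/R\bigr).
$$
Here $r\ell^{2-\gamma}\le r+r\delta^{-\gamma}D^2$, and there are at most $C|\ln\delta|$ values of $\ell$. The proof is complete.
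\end{proof}

Observe that $\sigma_*=1/s_*(\beta,\gamma)$ is the larger root of the quadratic equation
\begin{equation}\label{root}
(\sigma+1)(\sigma-1-\gamma)+2\beta=0,\quad\mbox{that is,}\quad\sigma=1+\gamma-\frac{2\beta}{\sigma+1}.
\end{equation}
At $\sigma=1$ the quadratic polynomial equals $2(\beta-\gamma)\le0$, so $1$ lies between the roots.

\subsection{Proof of Theorem~\ref{th1} and Corollary~\ref{cor}}
The case $\beta=0$ is contained in Theorem~\ref{th3}, so let $\beta>0$. Call $s\in[0,1]$ admissible if for every $t>0$ we have $\omega_t(r)\le Cr^s$ uniformly in $u_0$. Clearly $s=0$ is admissible.

Let $s$ be admissible and put $b=\beta s/(1+s)\le1$. Take any $\sigma>1+\gamma-2b$; note that $\sigma>1$. Given $t_0$ and a small dyadic $\delta$, set
$$
R=\delta^{\beta/(1+s)},\qquad D=CR^s=C\delta^b,\qquad r=\delta^\sigma.
$$
Then $\delta^\beta/R=\delta^b$. The quantities $r\delta^{\beta-\gamma}/R=\delta^{\sigma-\gamma+b}$ and $r\delta^{1-\gamma}$ tend to zero with $\delta$. Proposition~\ref{pro} gives
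$$
\omega_{4t_0}(\delta^\sigma)\le C\delta\ln^2\delta.
$$
As $t_0$ and $\sigma$ are arbitrary, every exponent less than $1/(1+\gamma-2b)$ is admissible. If $1/\bar\sigma$ is the supremum of the admissible exponents, it follows that $\bar\sigma\le1+\gamma-2\beta/(\bar\sigma+1)$. By (\ref{root}), $\bar\sigma\le\sigma_*$. This proves Theorem~\ref{th1}.

Now let $\varphi\in C^2$ satisfy (\ref{lpt}), and let $f(k)=\tau k+\xi\cdot\varphi(k)$ with $|\xi|=1$. Each segment $J$ contains a point where $|f'|\ge\theta:=c|J|^{1/\alpha}$. Since $|f''|\le C$, we have $|f'|\ge\theta/2$ on a subsegment of length $c\theta$. So (\ref{nd}) holds with $\gamma=2/\alpha$, and $s_*(2,2/\alpha)$ is the exponent in Corollary~\ref{cor}. By the finite speed of propagation \cite{Kr}, on a bounded set any e.s. coincides with an e.s. of large period. A dilation of $(t,x)$ reduces the period to $1$, and the corollary follows.

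\subsection{Proof of Theorem~\ref{th2}}
Since $s_*$ is continuous in $\beta$, we may increase $\beta$ slightly and assume that it is positive and not an integer.

\emph{Choice of exponents.} Consider all finite sequences of the form
$$
\sigma_1=1+\gamma-\beta,\qquad\sigma_{j+1}=1+\gamma-\beta+\frac{\sigma_j-1}{q_j},\qquad q_j>\frac{\max(\gamma,\sigma_j+1)}{\beta}.
$$
The supremum $\bar\sigma$ of their terms lies in $(1,1+\gamma]$ and satisfies
$$
\bar\sigma\ge1+\gamma-\beta+\frac{\beta(\bar\sigma-1)}{\max(\gamma,\bar\sigma+1)}.
$$
If $\bar\sigma+1\le\gamma$, this would give $\bar\sigma\ge\gamma+1$, which is absurd. Hence $\bar\sigma\ge1+\gamma-2\beta/(\bar\sigma+1)$, and $\bar\sigma\ge\sigma_*$ by (\ref{root}). We can therefore fix a sequence $\sigma_1,\dots,\sigma_N$ with $s\sigma_N>1$.

\emph{Blocks with large oscillation.} Fix any $w_0,d_0\in(0,1]$. For small $w_1$ put
$$
w_{j+1}=w_j^{q_j}\quad(j\ge1),\qquad d_{j+1}=c_1d_jw_j^{\gamma-\beta-1}w_{j+1}\quad(j\ge0).
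$$
By induction, $d_jw_j^{\gamma-\beta}=C_jw_j^{\sigma_j}$ for $j\ge1$, with $C_j>0$ independent of $w_1$. By the choice of $q_j$, condition (\ref{scales}) holds at each of the $N$ steps once $w_1$ is small enough. Start from the basic block with parameters $w_N,d_N$ and apply Lemma~\ref{lem5} $N$ times. We get a $(w_0,d_0,\Lambda)$-block with oscillation $(\delta,r)=(w_N,C_Nw_N^{\sigma_N})$. The constant $\Lambda$ does not depend on $w_0,d_0,w_1$, while $\delta r^{-s}\to\infty$ as $w_1\to0$.

\emph{Assembly.} Cover $[0,1]$ by $I_0=[0,1/4]$, consecutive segments $I_i$ of lengths $2^{-i-1}$, $i\ge1$, and $I_\infty=[3/4,1]$. Choose heights $1/4<y_0<y_1<\dots$ tending to some $y_\infty<3/4$. Choose $d^{(i)}>0$ so small that the strips $|x_2-y_i|\le d^{(i)}$ are disjoint. For $i\ge1$ take a $(|I_i|,d^{(i)},\Lambda)$-block with an oscillation $(\delta_i,r_i)$ such that
\begin{equation}\label{big}
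(d^{(i)})^2\delta_i\ge i\,r_i^s.
\end{equation}
On $I_i$ let $\varphi$ be the translated flux of this block. On $I_0$ and $I_\infty$ let it be a bump of aperture $1$. Then $\varphi\in C^\beta$ and $0\le\varphi_2(k)\le C_0k(1-k)$. For every segment $J\subset[0,1]$, at least one eighth of $J$ lies in a single $I_i$, so (\ref{nd}) holds.

In the unit square, center the $i$-th block at the point $(1/2,y_i)$. To $I_0$ and $I_\infty$ assign flat upward jumps of size $1/4$ along $x_2=y_0$ and $x_2=y_\infty$. Let $\underline u$ be the sum of these two jumps and the e.sub-s. of all the blocks, extended periodically. Define $\bar u$ likewise. The accumulation of strips causes no difficulty: if the blocks with $i>i_0$ are replaced by one flat jump, this jump satisfies (\ref{jump}), and the resulting functions converge uniformly as $i_0\to\infty$.

It remains to treat the jumps from $1$ to $0$ on the lines $x_2\in\Z$. We let them move with speed $C_0$, downwards for $\underline u$ and upwards for $\bar u$. Then they satisfy the respective inequalities (\ref{jump}), and they do not reach the strips up to some time $t_*>0$. Multiplying the flux by $t_*$ and rescaling time, we may assume that $t_*=1$. For $t>1$ put $\underline u=0$ and $\bar u=1$.

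We have obtained a periodic e.sub-s. and e.super-s. with a common initial function $u_0$. By the comparison principle \cite[Theorem~1.2]{Pa}, the e.s. satisfies $\underline u\le u\le\bar u$. Now (\ref{big}) gives $\omega_t(r_i)\ge i\,r_i^s/\Lambda$ for all $i\ge1$ and $t\in[0,1]$, as required.

\subsection{Proof of Theorem~\ref{th3}}
We use a Fourier version of Lemma~\ref{lem1}. Let $J\subset[0,1]$ be a segment of length $\delta$, $k_0=\min J$, and let $k$ be an interior point of $J$. Put $\mathbf A(v)=(v,\varphi(v),g(v))$. Maximizing a determinant in the linear span of the increments of $\mathbf A$ on $J$, we find at most $n+2$ levels $k_j\in J$ such that
$$
\mathbf A(v)-\mathbf A(k_0)=\sum_jc_j(v)(\mathbf A(k_j)-\mathbf A(k_0)),\qquad|c_j(v)|\le1\quad(v\in J),
$$
where the vectors in the sum are linearly independent. Let $P_j$ be the differential operator with symbol
$$
p_j(\tau,\xi)=\mathrm i\,(\tau,\xi)\cdot(A(k_j)-A(k_0))+(g(k_j)-g(k_0))|\xi|^2.
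$$
The length of the vector $p=(p_j)$ is comparable to the even convex function
$$
N(\tau,\xi)=\osc_{v\in J}\,(\tau v+\xi\cdot\varphi(v))+|\xi|^2\osc_Jg.
$$
This function is positive outside the origin, and $N\ge c_0\delta^\gamma|\xi|$ for $|\xi|\ge1$.

Let $\zeta(t)\in C_0^\infty(0,+\infty)$ be equal to $1$ on $[t_0,2t_0]$. The parabolic analogue of (\ref{trunc}) reads $\sum_jP_jc_j(\pi_{[k_0,k_i]}(u))=m_{k_i}-m_{k_0}$. Hence on $\R\times\T^n$
$$
P_i(\zeta\chi_k)=\mu_i-\sum_jP_jF_{ij},
$$
where the measures $\mu_i$ have total variation at most $C$, and $|F_{ij}|\le2|\zeta|\one_{\{u\in J\}}$. Take a smooth dyadic partition of unity $1=\sum_{l\ge0}\phi_l(\delta^{-\gamma}p)$, where $|p|\le2\delta^\gamma$ on the support of the first term and $|p|\sim2^l\delta^\gamma$ on the others. Then $\zeta\chi_k=f_1+f_2$, with
$$
\hat f_1=\phi_0\widehat{\zeta\chi_k}+\sum_{l\ge1}\sum_i\phi_l\frac{\bar p_i}{|p|^2}\hat\mu_i,\qquad
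\hat f_2=-(1-\phi_0)\sum_{i,j}\frac{\bar p_ip_j}{|p|^2}\hat F_{ij}.
$$
By Plancherel's theorem, $\|f_2\|_2^2\le C\int\zeta^2\one_{\{u\in J\}}dz$.

The $l$-th multiplier in $\hat f_1$ is supported in the symmetric convex body $\{N\le C2^l\delta^\gamma\}$. On this body the polynomials $2^{-l}\delta^{-\gamma}p$ and $2^{-l}\xi$ are bounded. By John's theorem, a linear change of variables makes the body comparable to the unit ball; after it these polynomials have bounded coefficients. Such a change preserves the $L^1$-norm of the kernel of a multiplier. So for $l\ge1$ and $|h|\le r$, the kernel of $(e^{\mathrm i\xi\cdot h}-1)\phi_l\bar p_i/|p|^2$ has norm at most $C2^{-l}\delta^{-\gamma}\min(1,2^lr)$. The kernel of $(e^{\mathrm i\xi\cdot h}-1)\phi_0$ has norm at most $Cr$. Summing over $l$, we get
$$
\|f_1(t,x+h)-f_1(t,x)\|_1\le Cr|\ln r|\delta^{-\gamma}.
$$
Since $\chi_k$ takes only the values $0$ and $1$, Chebyshev's inequality yields
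$$
\int_{t_0}^{2t_0}\!\!\int_{\T^n}|\chi_k(t,x+h)-\chi_k(t,x)|dz\le Cr|\ln r|\delta^{-\gamma}+C\int\zeta^2\one_{\{u\in J\}}dz.
$$
Integrate over $k\in J$ and sum over a partition of $[0,1]$ into segments of length $\delta$. The result is $\omega_{2t_0}(r)\le C(r|\ln r|\delta^{-\gamma}+\delta)$. It remains to choose $\delta\sim(r|\ln r|)^{1/(\gamma+1)}$.

\section{Conclusion}
Theorems~\ref{th1} and~\ref{th2} determine the critical exponent under condition (\ref{nd}) for all $n\ge2$ and $0\le\beta\le2$, $\beta<\gamma$. For $\beta=\gamma\le2$, Theorem~\ref{th1} gives every $s<1$. Several questions are not settled here. For $2<\beta<\gamma$ we have shown only that the exponent cannot exceed $s_*(\beta,\gamma)$, and we do not treat the conjecture of \cite{LPT} for smooth fluxes. The fluxes in Theorem~\ref{th2} are constructed to satisfy (\ref{nd}) rather than (\ref{lpt}), so we do not claim that Corollary~\ref{cor} is optimal. Finally, we have not considered the end point $s=s_*$, or the extension of Theorem~\ref{th1} with $\beta>0$ to equation (\ref{par}).

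\end{document}
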